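\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand\themain{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\id}{\mathrm{id}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\End}{\operatorname{End}}

\title{Robustly observable Lyapunov irregular sets on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lyapunov exponents and time averages are known to diverge on sets of positive Lebesgue measure for a dense set of diffeomorphisms in Newhouse domains. We prove that both can diverge for \emph{every} diffeomorphism in an open set, already in dimension two. On any closed surface, and on any closed manifold of higher dimension, we find a $\mathcal C^r$-open set of diffeomorphisms, with $r$ large, having a common wandering ball all of whose points are Lyapunov irregular and Birkhoff irregular. The ball may fill all but an arbitrarily small part of the manifold. This settles Takens' last problem for open sets, together with its counterpart for Lyapunov exponents, in the lowest possible dimension. The proof constructs a piecewise projective system which reproduces itself on a smaller scale and, in doing so, cancels any small perturbation.
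\end{abstract}

\maketitle

\section{Introduction}

The ergodic theorems guarantee that Lyapunov exponents and time averages converge almost everywhere for an invariant measure. They say nothing about an initial point chosen according to Lebesgue measure. This paper shows that convergence can fail on most of a surface, in a way that no small smooth perturbation can repair.

Let $f$ be a diffeomorphism of a closed connected Riemannian manifold $M$. As in \cite{KLNS2022}, we call $x\in M$ \emph{Lyapunov irregular} if $\frac1t\log\|Df^t(x)v\|$ has no limit as $t\to\infty$ for some non-zero $v\in T_xM$. We call it \emph{Birkhoff irregular} if $\frac1t\sum_{j<t}\varphi(f^j(x))$ has no limit for some continuous $\varphi$.

Following Ruelle \cite{Ruelle2001}, Takens \cite{Takens2008} asked for persistent classes of smooth systems whose Birkhoff irregular set has positive Lebesgue measure. Building on an example of Colli and Vargas \cite{CV2001}, Kiriki and Soma \cite{KS2017} found such diffeomorphisms densely in the $\mathcal C^r$ Newhouse domains, $2\le r<\infty$. Berger and Biebler \cite{BB2023} treated $r=\infty,\omega$; see also the survey \cite{Berger2026}. For Lyapunov exponents the first example is due to Ott and Yorke \cite{OY2008}. Kiriki, Li, Nakano and Soma obtained open sets of Lyapunov irregular points for uncountably many maps near the Colli--Vargas example \cite{KLNS2022}, and recently for a dense subset of the Newhouse domain \cite{KLNS2026}. These results in Newhouse domains all rest on infinitely many exact adjustments of the map, and they give no control of nearby maps. We replace dense sets by open sets.

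\begin{main}\label{thm:main}
There is an integer $r_0$ with the following property. Let $\dim M\ge2$ and let $W\subset M$ be a smoothly embedded closed ball of full dimension. Then some $\mathcal C^\infty$ diffeomorphism of $M$ has a neighborhood $\mathcal O$ in $\mathrm{Diff}^{r_0}(M)$ such that, for every $f\in\mathcal O$,
\begin{itemize}
\item[(1)] every point of $W$ is Lyapunov irregular;
\item[(2)] every point of $W$ is Birkhoff irregular;
\item[(3)] the sets $f^t(W)$, $t\ge0$, are pairwise disjoint and their diameters tend to zero.
\end{itemize}
\end{main}

Thus (1)--(3) hold on a non-empty open subset of $\mathrm{Diff}^r(M)$ for each $r_0\le r\le\infty$. The dimension is optimal, since a circle diffeomorphism has no irregular point of either kind.

\begin{rem}[Physical measures]
The complement of $W$ can have arbitrarily small volume, and it contains the basins of all physical measures of all $f\in\mathcal O$. Hence the part of Palis' conjecture \cite{Palis2000} which asserts that these basins have full volume for a dense set of systems fails on every closed surface for large $r$.
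\end{rem}

\begin{rem}[Limits of Theorem \ref{thm:main}]
On a surface we obtain one irregular direction at each point, whereas \cite{KLNS2022,KLNS2026} obtain an open cone for their non-robust examples. On an orientable surface our diffeomorphisms reverse orientation, and reflections are used essentially in Lemma \ref{lem:protect}. We do not know whether either restriction can be removed. The integer $r_0$ is very large and we have not estimated it.
\end{rem}

\subsection{Idea of the proof of Theorem \ref{thm:main}: a machine that repairs its own copy}

We let the diffeomorphism make the infinitely many adjustments itself. Section \ref{s:dyn} describes finitely many projective maps which act as a programmable machine. A point near $(c,0)$ stands for line $c$ of a program, and its displacement from $(c,0)$ is the datum on which the program acts. We write a program that applies to the datum the maps of the machine itself. This defines a renormalization, and we arrange that it reduces every small perturbation.

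A perturbation is a projective vector field plus a remainder. The projective part is cancelled exactly, to first order, by passing through the same maps in many different frames (Section \ref{s:proj}). The remainder is mostly flattened by zooming in. Where the datum must be seen at full size, it is cancelled by an identity in $\mathfrak{sl}_3$ (Section \ref{s:rest}). A ball then descends through all the levels of renormalization. On each level it spends a definite fraction of the elapsed time in each of two regions, which contract area at very different rates. This causes both irregularities.

Several ideas come from elsewhere. Moore \cite{Moore1991} embedded machines in surface maps, and our loops are those of Minsky's counter machines \cite{Minsky1967}. Self-simulation as a defense against errors is due to G\'acs \cite{Gacs2001}; see also \cite{DRS2012}. Cancelling unknown errors along a path in a group, and iterating this, is the principle of Eulerian decoupling and dynamically corrected gates in quantum control \cite{VK2003,KV2009,KLV2010}. The loss of derivatives is absorbed by rapid convergence, as in KAM theory.

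\section{Dynamics}\label{s:dyn}

\subsection{Letters and programs}

Write $z=(x,y)$ and $\mathbf e=x\partial_x+y\partial_y$. The Lie algebra $\g\cong\mathfrak{sl}_3$ of projective vector fields has a basis consisting of $x\partial_x$, $y\partial_y$ and the six root vectors $\partial_x,\partial_y,y\partial_x,x\partial_y,x\mathbf e,y\mathbf e$. We write $\g_R$ for the span of this basis over a ring $R$, $\exp E$ for the time-one map of $E$, and $g^*E=(Dg)^{-1}E\circ g$. By Burnside's theorem, the operators $(\exp E)^*$ of the root vectors generate a subring of finite index in $\End\g_{\mathbb Z}$. Fix a multiple $q$ of $6$ and of this index, and put $\mathbb A=\mathbb Z[1/q]$.

Two large integers $n,N$ are chosen later. The machine depends on parameters $\lambda=(\lambda_0,\dots,\lambda_n)\in(0,1)^{n+1}$. Put
\[
\mu=\lambda_0,\qquad\kappa=\lambda_1,\qquad\sigma=\kappa^{128},\qquad
\lambda^+=(\lambda_0,\lambda_2,\dots,\lambda_n,\lambda_1^2).
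\]
We call $\lambda$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\frac1{20N}\le\mu\le\frac1{10N},\qquad
1+\frac1{2n}\le\frac{\log\lambda^+_j}{\log\lambda_j}\le1+\frac2n\quad(1\le j\le n).
\end{equation}
Then $\kappa^2\le\lambda_j\le\kappa$ for $j\geq1$. All estimates concern admissible $\lambda$ with $\kappa\to0$. Constants in $O(\cdot)$ may depend on $n$, on the program and on the order of differentiation. An \emph{absolute} constant depends on none of these.

A \emph{letter} is one of the following symbols, with its action on a \emph{datum} $z$.
\begin{itemize}
\item The \emph{direct} letters $\mathsf f(z)=(x,-y)$, $\mathsf t(z)=(x+1,y)$, $\mathsf u(z)=(x+y,y)$ and $\mathsf d_\alpha(z)=(x,\alpha y)$, where $\alpha$ or $1/\alpha$ is a prime factor of $q$ or some $\lambda_j$.
\item The involutions $\mathsf s(z)=(y,x)$, $\mathsf i(z)=(x,-y)/(1+y)$ and $\mathsf p(z)=(x,-y)/(1+\sigma y)$.
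\item The \emph{jump} $\mathsf j$ and the \emph{gates} $(T,j)$, which act as the identity. Here $T$ is one of nineteen \emph{tests} listed below, and $j=1,2,\dots$ numbers the finitely many \emph{classes} of $T$.
\item Two \emph{erasers} $\mathsf a,\mathsf b$, both acting as $\pi(z)=(x,0)$.
\end{itemize}
The letter $\mathsf i$ is meant for data with $y\in I$, where $I=\{\theta^{-1}\le1+y\le\theta\}$ and $\theta=1+10^{-5}$. It preserves this strip.

Words are read from left to right, and the \emph{product} of a word is the composed map. We abbreviate $\mathsf d_\kappa^m$ to $\mathsf d_{\kappa^m}$. The homothety of ratio $\alpha^m$ is always spelled $(\mathsf d_\alpha\mathsf s\,\mathsf d_\alpha\mathsf s)^m$. An \emph{instruction} is a test or a letter other than a gate.

A \emph{step} is a triple $(c,a,c')$ consisting of a letter $a$ and two integer \emph{addresses}, the source $c$ and the target $c'$. We require $c'=c+j$ for the gate $(T,j)$, nothing for $\mathsf j$, and $c'=c+1$ otherwise. A \emph{program} is a set of steps with addresses in $\{0,\dots,N\}$ such that the address $2$ is not a target, and two steps with a common source or a common target are gates of the same test. A \emph{run} is a sequence of steps, each starting at the target of the previous one.

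\subsection{The machine}

The machine is a finite directed graph. Each vertex carries a plane with coordinates $(X,Y)$, and each edge $e$ carries a map $g_e=g_e(\lambda)$. One vertex is the \emph{hub}. Each instruction has its own route from the hub to the hub, and the table lists the maps of its successive edges. A bracket denotes a loop at the vertex between the two neighboring edges. We put $\tau=(X+1,Y)$, $\tau_1=(X-1+\mu(1+Y),Y)$ and $\tau_2=(X+1-\mu,Y)$.
\[
\begin{array}{ll}
\text{direct }a: & \sigma\,a(X/\sigma,Y/\sigma),\ \ \tau\\
\mathsf s: & \id,\ \ [(X-1,Y+1)],\ \ \mathsf s,\ \ \tau\\
\mathsf j: & \id,\ \ [(X+\mu,Y)],\ \ \id,\ \ [(X-1,Y)],\ \ \id,\ \ [\tau_2],\ \ \id\\
\mathsf p: & \id,\ \ [\tau_1],\ \ \mathsf i,\ \ [\tau_2],\ \ \tau\\
\mathsf i: & (X,Y/\sigma),\ \ \id,\ \ [\tau_1],\ \ \mathsf i,\ \ [\tau_2],\ \ (X,\sigma Y),\ \ \tau\\
\text{test }T: & (\sigma^2X,Y/\sigma),\ \ (\sigma^{-2}X+j,\sigma Y),\ \ \id\\
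\mathsf a,\ \mathsf b: & (\sigma^2X,\sigma^4Y),\ \ (\sigma^{-2}X,0),\ \ \tau
\end{array}
\]
In the route of $T$ the middle entry stands for parallel \emph{gate edges}, one for each class $j$. The middle edges of the last two routes are the \emph{erasing edges} $e_{\mathsf a},e_{\mathsf b}$.

To \emph{execute} a step $(c,a,c')$, follow its route and go $c$ times around each loop, except that the first and third loops of $\mathsf j$ are taken $c'$ times. By inspection, the result is
\begin{equation}\label{eq:exec}
(c,0)+\sigma z\longmapsto(c',0)+\sigma\,a(z).
\end{equation}

The hub and the eight vertices with a loop each have an \emph{out-test}, with one class per outgoing edge, and an \emph{in-test}, with one class per incoming edge. The in-test of the hub has one extra class. The nineteenth test is the \emph{call test}, with $1134$ classes. Note that the graph does not depend on the program.

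The program determines the domains. Let $e$ be an edge other than a gate edge. Execute all steps of the program on the datum $0$ (on all data in $\{0\}\times I$ for the letter $\mathsf i$), record the points at which $e$ is entered, and set $\sigma=0$ in the result. This gives a finite disjoint union $K_e$ of points and segments, which depends only on the program and on $\mu$.

To each class we attach a compact set $J_{T,j}\subset\mathbb R$. For out-tests and in-tests it is the set of $X$-coordinates of $K_e$ and of $g_e(K_e)$, respectively. The one exception is the in-test in the route of $\mathsf s$, where we take $Y$-coordinates. The extra class at the hub gets $\{2\}$, and the $j$-th class of the call test gets $[10j-3,10j+3]$. Finally we add the point $-j$ to every $J_{T,j}$.

For a gate edge put $K_e=\{0\}\times J_{T,j}$. We regard $T$, applied to $Y$, as both the out-test at the start of its gate edges and the in-test at their end. For every edge let $P_e=P_e(\lambda)$ be the closed $\kappa$-neighborhood of $K_e$ in the maximum norm.

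\begin{lem}\label{lem:disj}
For small $\kappa$, the edges leaving a vertex have disjoint domains $P_e$, and the edges entering a vertex have disjoint images $g_e(P_e)$.
\end{lem}

\begin{proof}
The maps of the edges entering the hub or a loop vertex do not depend on $\kappa$. So it suffices to check that the sets $J_{T,j}$ of each test are disjoint. At the hub this is the definition of a program. At a loop vertex the recorded points are $(i,j)$, or have $X=i+j\mu$ or $X=i+j\mu(1+Y)$, with integers $0\le i,j\le N$. The two classes are distinguished by whether $i=0$ or by whether $j=0$, with two exceptions. The first loop of $\mathsf j$ is left, and the second is entered, exactly when $(i,\mathsf j,j)$ is a step. This is unambiguous because the source and the target of a jump determine each other.
\end{proof}

\subsection{Renormalization}

Given integers $A$ and $r$, let $\mathcal M(\lambda)$ be the set of families of $\mathcal C^r$ maps $f_e\colon P_e\to\mathbb R^2$ of the following form. For a non-erasing edge,
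\begin{equation}\label{eq:class}
f_e=g_e\circ(\id+\Xi_e+Z_e),\quad \Xi_e\in\g,\quad|\Xi_e|\le\kappa^{2A},\quad|D^jZ_e|\le\kappa^{3A-j}\ \ (0\le j\le r).
\end{equation}
For an erasing edge,
\begin{equation}\label{eq:class2}
f_e=\Lambda\circ(\pi+Z_e),\qquad\Lambda=\operatorname{diag}(\sigma^{-2},\sigma^2),\qquad\|Z_e\|_{\mathcal C^2}\le\sigma^8.
\end{equation}
For a path $w$ in the graph, $f_w$ denotes the composition along $w$. To say that it is defined includes that each edge is entered within its domain.

\begin{prop}\label{prop:ren}
There are integers $A,n,r,\vartheta\ge2$, a program, and paths $\omega$ and $\varsigma(e)$ from the hub to the hub, one $\varsigma(e)$ for each edge $e$, with the following properties.
\begin{itemize}
\item[(a)] If $e$ is not erasing, $\varsigma(e)$ has length less than $\vartheta$ and contains no erasing edge. If $e$ is erasing, $\varsigma(e)$ contains $e$ exactly $\vartheta$ times and avoids the other erasing edge. The path $\omega$ contains $e_{\mathsf a}$ once and, later, $e_{\mathsf b}$ once.
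\end{itemize}
Let $\lambda$ be admissible, $\kappa$ small and $(f_e)\in\mathcal M(\lambda)$. Then there are $\lambda'$ with $|\log(\lambda'_j/\lambda_j^+)|\le\kappa$, and projective maps $\Phi_v$ from the plane of each vertex $v$ to that of the hub, such that:
\begin{itemize}
\item[(b)] For each edge $e\colon v\to v'$ the map $f'_e=\Phi_{v'}^{-1}\circ f_{\varsigma(e)}\circ\Phi_v$ is defined on $P_e(\lambda')$, and $(f'_e)\in\mathcal M(\lambda')$. On $P_e(\lambda')$ we have $\|(D\Phi_v)^{-1}\|\le\kappa^{-A}$, and $D(f_w\circ\Phi_v)=O(1)$ for all initial segments $w$ of $\varsigma(e)$.
\item[(c)] For $|z|\le1$, writing $\sigma'$ for the value of $\sigma$ at $\lambda'$,
\[
f_\omega\big((2,0)+\sigma z\big)=\Phi_{\rm hub}\big((2,0)+\sigma'z'\big),\qquad z'=\frac{\sigma^3}{\sigma'}\big(\pi(z)+O(\sigma^4)\big)
\]
in the $\mathcal C^1$ sense. Along initial segments of $\omega$ the derivative in $z$ is $O(\sigma)$.
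\end{itemize}
\end{prop}

\section{Key lemmas}

In this section runs contain no erasers. Suppose that each $g_e$ is replaced by $g_e\circ(\id+X_e)$. Let $h_i$ send the initial datum of a run to the point at which its unperturbed execution enters its $i$-th edge $e_i$. The \emph{error} of the run is the vector field $\sum_ih_i^*X_{e_i}$. To first order, the product $g$ of the run becomes $g\circ(\id+\err)$. If $w$ has product $g$, then
\begin{equation}\label{eq:coc}
\err(ww')=\err(w)+g^*\err(w').
\end{equation}
The error is linear in $(X_e)$, so we treat $\Xi_e$ and $Z_e$ separately.

\subsection{Projective errors}\label{s:proj}

Let $X_e=\Xi_e\in\g$. In the execution of a step, $h_i^*$ is a polynomial of degree at most two in the addresses and the number of turns made so far. Summing over the turns, the error of a step is a $\g$-valued polynomial $E_a(c)$, or $E_{\mathsf j}(c,c')$, of degree at most three. We treat the coordinates of the coefficients of these polynomials as independent symbols. Let $\mathcal L$ be the free module on them over $\mathbb B=\mathbb A[\lambda_0^{\pm1},\dots,\lambda_n^{\pm1}]$. Errors are then elements of $\g_{\mathbb B}\otimes\mathcal L$. The words constructed below depend neither on the perturbation nor on the value of $\lambda$.

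Call $\mathsf f,\mathsf t,\mathsf u,\mathsf s,\mathsf i$ and $\mathsf d_p^{\pm1}$ ($p\mid q$) the \emph{rational} letters. Each has an inverse word $\bar a$, where $\bar{\mathsf i}=\mathsf i$ and the other $\bar a$ avoid $\mathsf i$. So each rational word $w$ has an inverse word $\bar w$. A word is \emph{legal} on a set if, for data in this set, it applies $\mathsf i$ only where $y\in I$. For a closed ball $B$ centered at $0$, let $\Gamma_B$ be the monoid of those products of rational words legal on $B$ which map $B$ into itself.

\begin{lem}\label{lem:ring}
The operators $g^*$ with $g\in\Gamma_B$ and $g(B)\subset\mathbb R\times I$ generate $\End\g$ as a convex cone. Every element of $\End\g_{\mathbb A}$ is a finite sum of operators $g^*$ with $g\in\Gamma_B$.
\end{lem}

\begin{proof}
Take $g(z)=v+sL\,k(z)$, where $k(z)=z/(1+\xi\cdot z)$, the vectors $v,\xi\in\mathbb A^2$ are small, $L$ is a signed permutation matrix and $s=q^{-m}$. As $m\to\infty$, $s\,g^*E$ tends to $k^*u$, where $u$ is the constant field $L^{-1}E(v)$. The matrices $L$ come in opposite pairs and span all matrices. The evaluations at the points $v$ separate $\g$. The fields $k^*u=(1+\xi\cdot z)(u+(\xi\cdot u)z)$ span $\g$. So the cone is dense, and being convex it is everything.

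By rationality, a negative integer multiple of the identity is a sum of operators $g^*$. Hence so is $-\id$, and the sums form a ring $\mathcal R$. Let $D$ be the homothety of ratio $1/q$. By the Cayley--Hamilton theorem $D^*$ is invertible in $\mathcal R[1/q]$. For a root vector $E$ and large $m$ we have $\exp(q^{-m}E)\circ D\in\Gamma_B$. Taking powers gives $(\exp E)^*\in\mathcal R[1/q]$. By the choice of $q$, $\mathcal R$ contains $q^l\End\g_{\mathbb Z}$ for some $l$. Since $(D^*)^m$ has a diagonal entry $q^{-m}$, it follows that $\mathcal R=\End\g_{\mathbb A}$.
\end{proof}

\begin{lem}\label{lem:const}
Suppose that the errors $E_a$ of the rational letters do not depend on the address. Given $B$, there are a projective field $G$, depending $\mathbb A$-linearly on $(E_a)$, and rational words $\hat a$ with product $a$, such that $\err(\hat a)=a^*G-G$. The word $\hat a$ is legal at all points of $B$ at which $a$ is legal.
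\end{lem}

\begin{proof}
In this proof we work over $\mathbb A$. A \emph{relator} is a rational word with product $\id$. Let $\Sigma_0$ be the set of errors of relators legal on $B$. It is closed under addition.

\emph{Step 1: $\Sigma_0$ is a module over $\End\g_{\mathbb A}$.} Choose words $w_1,\dots,w_l$ whose products $g_i$ are as in the first assertion of Lemma \ref{lem:ring} and already generate the whole cone. Let $w$ be legal on $B$. By \eqref{eq:coc}, the error of $\rho=w\bar w\,w_1\bar w_1\cdots w_l\bar w_l$ is $\sum_a\mathcal A_a\err(a\bar a)$, with rational operators $\mathcal A_a$. Choose integers $m>0$ and $m_{a,i}\ge0$ such that $m\mathcal A_a+\sum_im_{a,i}g_i^*=0$ for all $a$. In $\rho^m$, insert all the words $(a\bar a)^{m_{a,i}}$ after one copy of $w_i$. The result is legal on $B$, has error zero and begins with $w\bar w$. Hence $-\err(w\bar w)\in\Sigma_0$.

If now $w$ has product $g\in\Gamma_B$ and $\rho$ is any relator legal on $B$, then
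\[
g^*\err(\rho)=\err(w\rho\bar w)-\err(w\bar w)\in\Sigma_0.
\]
Lemma \ref{lem:ring} gives the claim. Conjugating by a strong contraction, we see also that $\Sigma_0$ contains the error of every relator which is legal near $0$.

\emph{Step 2: rigidity.} By Step 1, errors modulo $\Sigma_0$ lie in $\g_{\mathbb A}\otimes\mathcal Q$ for some $\mathbb A$-module $\mathcal Q$. The first order deformations $\tilde a=a\circ(\id+E_a)$, with coefficients in $\mathcal Q$, satisfy all relations that are legal near $0$. We show that they are conjugate to the trivial deformation.

Averaging over the group of order $8$ generated by $\mathsf f$ and $\mathsf s$, we may assume that this group is not deformed. A diagonal map $d$ commutes with both coordinate reflections, so $\tilde d$ is diagonal. For a root vector $E$, write the deformation of $\exp E$ as $\exp(E+\xi)$. This determines $\xi$, because $(\operatorname{ad}E)^3=0$ and $6$ is invertible.

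If $d_*E=mE$ with an integer $m$, the relation $d\exp(E)d^{-1}=\exp(E)^m$ gives $\tilde d_*(E+\xi)=m(E+\xi)$. For the reflections this forces $\xi=\alpha_EE+\beta_EE^-$, where $E^-$ is the opposite root vector. For $m=2$ it gives $\beta_E/2=2\beta_E$, so $\beta_E=0$. For $d=\mathsf d_p$ and $E=\partial_x,\partial_y$ it gives $\tilde d=d$.

The symmetry $\mathsf s$ gives $\alpha_{\partial_x}=\alpha_{\partial_y}$. The group commutator relations corresponding to $[\partial_y,y\partial_x]=\partial_x$ and $[\partial_x,y\mathbf e]=y\partial_x$ then give $\alpha_{y\partial_x}=0$ and $\alpha_{\partial_x}+\alpha_{y\mathbf e}=0$. A conjugation by an infinitesimal homothety removes what is left. Since $\mathsf i=\mathsf f\circ\exp(-y\mathbf e)$, no letter remains deformed. In all relations used, the orbit of $0$ meets $\mathsf i$ only on $y=0$, so they are legal near $0$.

Thus $a^*G-G-E_a\in\Sigma_0$ for some $G$. Let $\hat a$ be a relator with this error, followed by $a$.
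\end{proof}

\begin{lem}\label{lem:perfect}
For the actual polynomial errors, the conclusion of Lemma \ref{lem:const} holds with a polynomial $G(c)$ of degree at most three: if $\hat a$ is written on the consecutive addresses from $c$ to $c'$, its error is $a^*G(c')-G(c)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:const} to the coefficients of $c^3$, obtaining a field $G_3$. The error of $\hat a$ minus $a^*(c'^3G_3)-c^3G_3$ has degree at most two in $c$, and the subtracted terms telescope along runs. So we may regard the words $\hat a$ as new letters with errors of degree at most two. Four rounds remove everything. The words of Lemma \ref{lem:const} do not depend on the errors. We choose those of the last round first, and for each earlier round take a ball containing all points visited by the later ones.
\end{proof}

Let $B$ now be the unit ball. By Lemma \ref{lem:ring} there is a finitely generated submonoid $\Gamma\subset\Gamma_B$ such that every element of $\End\g_{\mathbb A}$ is a sum of operators $g^*$ with $g\in\Gamma$. Apply Lemma \ref{lem:perfect} on a ball containing all points visited from $B$ by words for the generators of $\Gamma$, followed by their inverse words, and by the words in (B2) below.

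\emph{For the rest of this subsection we subtract $a^*G(c')-G(c)$ from the error of every step.} Then each $g\in\Gamma$ has error-free words $\hat g$ and $\check g$, with products $g$ and $g^{-1}$, legal on $B$ and $g(B)$. For $g=\id$ we take the empty word.

A \emph{block} is a run with increasing addresses and product $\id$ which is legal on $B$. It can be translated to start at any address $t$, and its error is a polynomial $E(t)$ of degree at most three. A block with $E\equiv0$ is a \emph{wait}.

Fix $g_0=\id,g_1,\dots,g_{m-1}\in\Gamma$ with $\sum g_i^*=0$. For any shifts $t_i$, the operation
\begin{equation}\label{eq:lower}
E(t)\longmapsto\sum_ig_i^*E(t+t_i)
\end{equation}
lowers the degree, so any four such operations annihilate $E$.

\begin{lem}\label{lem:wait}
There are waits advancing the address by any sufficiently large amount. For any $b<t$ there is an error-free run from $t$ to $b$, with product $\id$ and legal on $B$, whose addresses other than $b$ are distinct and at least $t$. These runs use only jumps and rational letters.
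\end{lem}

\begin{proof}
Put $\Theta(w)=(\hat g_{m-1}w\check g_{m-1})\cdots(\hat g_1w\check g_1)\,w$, and let $\mathsf j_\Delta$ be the jump by $\Delta$. By \eqref{eq:lower}, $\Theta^4(\mathsf j_\Delta)$ is error-free. It changes the address by $m^4\Delta+\ell$, where $\ell$ does not depend on $\Delta$.

Consider the sums of coefficients of all integer relations among the $g^*$, $g\in\Gamma$. They form an ideal $k\mathbb Z$, and $\mathbb Z/k$ is a quotient ring of $\End\g_{\mathbb A}$. This matrix ring has no non-zero commutative quotient, so $k=1$. In a relation with coefficient sum $1$, replace each $-g^*$ by $\sum_{i\ge1}g_i^*g^*$. We get a family with sum zero whose size is $1$ modulo $m$. Using it in place of $(g_i)$ gives further waits. The lengths of all these waits have greatest common divisor $1$, which proves the first assertion.

After a wait we may assume that $t-b+2\ell=m^4\Delta_0$ with an integer $\Delta_0>3\ell$. Then $\Theta^4(\mathsf j_\Delta)\,\Theta^4(\mathsf j_{-\Delta-\Delta_0})$ ends with a jump to $b$. Until the first backward jump its addresses increase and lie within $2\ell$ of the points $t+i\Delta$. After the $i$-th backward jump they lie within $2\ell$ to the right of $t+(m^4-i)\Delta-i\Delta_0$. For large $\Delta$ they are therefore as required.
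\end{proof}

The following are the \emph{basic} blocks.
\begin{itemize}
\item[(B1)] A forward jump.
\item[(B2)] The word $D\,a\,\bar a\,\bar D$, where $a$ is rational, $D$ is a fixed rational homothety with $D(B)\subset\mathbb R\times I$, and all letters except the displayed $a$ are replaced by their error-free words.
\item[(B3)] $\mathsf d_{\lambda_j}w\,\mathsf d_{\lambda_j}^{-1}\bar w$, where $w$ is $\mathsf f$, $\mathsf{sfs}$, $\mathsf t$, or a forward jump with $\bar w$ empty.
\item[(B4)] $\mathsf p\,\mathsf d_\sigma\,\mathsf i\,\mathsf d_\sigma^{-1}$.
\item[(B5)] A gate $(T,j)$, conjugated by $z\mapsto\kappa^2z+(0,-j)$.
\end{itemize}
Let $\Sigma$ be the set of finite sums of terms $\lambda^k\mathcal AE(t_0)$, where $\lambda^k$ is a Laurent monomial, $\mathcal A\in\End\g_{\mathbb A}$, $t_0\in\mathbb Z$ and $E$ is the error of a basic block. Such a sum has \emph{degree} at most $d$ if $\sum_j|k_j|\le d$ in all its terms.

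For $\nu\in\mathcal L^{n+1}$ and a product $g=g(\lambda)$, put $\partial_\nu g=(Dg)^{-1}\sum_j\nu_j\lambda_j\,\partial g/\partial\lambda_j$. This is the error caused by changing each $\lambda_j$ to $\lambda_je^{\nu_j}$. It obeys \eqref{eq:coc} and vanishes on blocks.

\begin{lem}\label{lem:correct}
{\rm(1)} There is $\nu$ such that, for every step with letter $a$, its error minus $\partial_\nu a$ belongs to $\Sigma$ and has absolutely bounded degree.

{\rm(2)} Every element of $\Sigma$ is the error of a block starting at any prescribed address. If the element has degree at most $d$, the partial products $h$ of the block satisfy, in supremum norms on $B$,
\begin{equation}\label{eq:tame}
\|h\|+\|Dh\|=O(1),\qquad\|Dh\|\,\|(Dh)^{-1}\|=O(\sigma^{-1}),\qquad\|(Dh)^{-1}\|=O(\kappa^{-2d}\sigma^{-1}).
\end{equation}
\end{lem}

\begin{proof}
(1) Work modulo $\Sigma$, which is a module over $\End\g_{\mathbb B}$. Forward jumps have error zero by (B1). So have all jumps, because each value of a polynomial in $c'$ is an integer combination of its values at large integers. Rational letters have error zero by (B2). By (B3) with jumps, the errors of $\mathsf d_{\lambda_j}^{\pm1}$ do not depend on the address and cancel each other. By the other blocks (B3), the error of $\mathsf d_{\lambda_j}$ is invariant under both reflections and under $\mathsf t$. Hence it has the form $\nu_j\,y\partial_y$, which defines $\nu_j$. Finally (B4) and (B5) give the assertion for $\mathsf p$ and for the gates.

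(2) Let $w$ be any block, with error $E$. Four operations \eqref{eq:lower}, with shifts $t_i=iU$, $imU$, $im^2U$ and $im^3U$, give an identity
\[
-E(t_0)=\sum_{l=1}^{m^4-1}k_l^*E(t_0+lU),\qquad k_l\in\Gamma,
\]
for every integer $U$. Given $g\in\Gamma$ and a starting address, take $U$ large. Write $w$ at the addresses $t_0+lU$, conjugated by the error-free words for $k_l\circ g$, and fill the gaps with waits. This block has error $-g^*E(t_0)$. Concatenating such blocks, we realize every sum of terms $\mathcal AE(t_0)$. This settles $d=0$.

Now let $D$ be the homothety of ratio $\lambda_j$. If $\xi$ can be realized, write a block $w$ with error $\xi$ directly after $D$. Then $D^*\xi$ is the difference of the errors of the blocks $DwD^{-1}$ and $Dw_0D^{-1}$, where $w_0$ is a wait as long as $w$. By the previous paragraph, all $\mathcal AD^*\xi$ can be realized. The operator $D^*$ is diagonal and has $\lambda_j$ and $\lambda_j^{-1}$ among its entries, so $\lambda_j^{\pm1}\id$ is a sum of operators $\mathcal AD^*\mathcal A'$. Induction on $d$ proves the first assertion.

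In the resulting block, each basic block is enclosed only in fixed rational words and in at most $d$ contracting homotheties, each of ratio at least $\kappa^2$. This gives \eqref{eq:tame}.
\end{proof}

\subsection{The remaining errors}\label{s:rest}

Now let $X_e=Z_e$ with $\|Z_e\|_{\mathcal C^4}\le\varepsilon$. We consider data in a rectangle $Q$ independent of $\kappa$. A run has \emph{defect} $R$ if, on the data under consideration, its error differs from a single element of $\g$ by $O(R\varepsilon)$.

For a projective map $h$ on $Q$ put $\chi(h)=\|Dh\|^2\|(Dh)^{-1}\|$, in supremum norms. If $h(Q)$ lies in a convex part of $P_e$, we may replace $Z_e$ by an affine Taylor polynomial. So $h^*Z_e$ is within $O(\chi(h)\varepsilon)$ of $\g$. Suppose that the partial products before and after a step have $\chi=O(\chi_0)$. Reading off the scalings in the routes, we see that the step contributes a defect
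\begin{equation}\label{eq:flat}
\begin{cases}
\sigma\chi_0&\text{for letters other than $\mathsf i$ and gates, on data of size $o(\kappa/\sigma)$},\\
\sigma^{-3}\chi_0&\text{for $\mathsf i$ and gates, if the image of $Q$ has diameter $o(\kappa)$}.
\end{cases}
\end{equation}
In the second case the data are understood to be bounded, with $y$ within $o(\kappa)$ of $I$ or of $J_{T,j}$. The next lemma treats $\mathsf i$ and the gates when the image of $Q$ is not small.

\begin{lem}\label{lem:protect}
{\rm(1)} For each gate $(T,j)$ there is a word $\mathsf G_{T,j}$ with product $\id$ which contains this gate $567$ times, in $81$ groups of seven. Its other letters do not depend on $j$. If the sources in each group form an arithmetic progression, it has defect $\kappa^{31}$ on bounded data with $y$ within $o(\kappa)$ of $J_{T,j}$.

{\rm(2)} There is a word with product $\mathsf i$ which contains $\mathsf i$ exactly $567$ times, each time in the form $\mathsf s\,\mathsf G_{T,j}\,\mathsf s\,\mathsf i\,\mathsf s\,\mathsf G_{T,j}\,\mathsf s$. Here $T$ is the call test and $j$ runs through any $567$ consecutive classes. If $\mathsf i$ is always executed at address $0$, the word has defect $\kappa^7$ on data with $|x|\le1$ and $y$ within $o(\kappa)$ of $I$.

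Jumps may be inserted anywhere in these words. Every edge $e$ is entered within $o(\kappa)$ of $K_e$.
\end{lem}

\begin{proof}
Let $\gamma$ be $\id$ in (1) and $\mathsf i$ in (2). Put $D_s(x,y)=(sx,y)$, which commutes with $\gamma$. Call a field \emph{fibered} if it has the form $F=\alpha(y)\partial_y+\beta(y)x\partial_x$, and write $F=(\alpha,\beta)$. The operator $\gamma^*$ preserves the fibered fields, those among them with $\alpha=0$, and the fields $\phi(y)\partial_x$.

\emph{Step 1: seven passes.} A gate at address $c$ enters its gate edge at $(\sigma^2c+\sigma^3x,y)$. By Taylor's formula in the first variable, its error modulo $\g$ is
\begin{equation}\label{eq:gate}
\big(\phi_0(y)+c\,\phi_1(y)\big)\partial_x+F+O(\sigma\varepsilon).
\end{equation}
Here $F$ is fibered, $\|F\|_{\mathcal C^3}=O(\varepsilon)$, and $\phi_0,\phi_1,F$ do not depend on $c$.

At address $0$, the letter $\mathsf i$ takes no loop. Its three middle edges are entered at $(\sigma x,y)$, or at the same expression in $\mathsf i(z)$. So its error has the form \eqref{eq:gate} with $c=0$. Precede it by the shear $x\mapsto x+10j(1+y)$ and follow it by the translation $x\mapsto x-10j$. The product is still $\mathsf i$, and the error has the form \eqref{eq:gate} with $c=j$. For $|x|\le2$, the first coordinate just before and just after $\mathsf i$ lies in $[10j-3,10j+3]$. So once (1) is proved we may insert $\mathsf s\,\mathsf G_{T,j}\,\mathsf s$ at both places, which changes the remainder to $O(\kappa^{31}\varepsilon)$.

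In either case make seven such passes, with $c$ in arithmetic progression, and conjugate the $i$-th by $D_{1/w_i}$, where
\[
(w_1,\dots,w_7)=(1,1,-1,-2,-1,1,1).
\]
The conjugation multiplies the first term of \eqref{eq:gate} by $w_i$ and fixes $F$. Both $\sum w_i$ and $\sum iw_i$ vanish over the odd $i$ and over the even $i$. We obtain a word with product $\gamma$ whose error modulo $\g$ is the fibered field $4F+3\gamma^*F$, plus $O(R\varepsilon)$. Here $R=\sigma$ in (1) and $R=\kappa^{31}$ in (2). The fibered field is the same for all copies of the word.

\emph{Step 2: an identity.} Put $U_0=\partial_x$, $U_1=y\partial_x$, $V_0=-x\mathbf e$ and $V_1=x\partial_y$. For $F=(\alpha,\beta)$ and $\psi=\psi(y)$,
\begin{align*}
[U_0,F]&=\beta\,\partial_x,&[V_0,\psi\partial_x]&=(y\psi,\ 2\psi-y\psi'),\\
[U_1,F]&=(y\beta-\alpha)\partial_x,&[V_1,\psi\partial_x]&=(-\psi,\ \psi').
\end{align*}
Therefore
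\begin{equation}\label{eq:cas}
\mathcal KF:=[V_0,[U_0,F]]+[V_1,[U_1,F]]=(\alpha,\ 3\beta-\alpha').
\end{equation}
So $1-\mathcal K$ maps fibered fields to those with $\alpha=0$, and $1-\mathcal K/3$ annihilates the latter.

\emph{Step 3: nine passes.} Let $s\in[\kappa^{64},\kappa^8]$ be a power of $\kappa$, let $t\in\frac16\mathbb Z$, and consider the four maps
\[
g=\exp(\pm U_i)\circ D_s\circ\exp(\pm stV_i),\qquad i=0,1,
\]
with equal signs. They move $y$ by $O(s)$, and
\[
g^*F=F\pm s^{-1}[U_i,F]+t\,[V_i,[U_i,F]]+O(s\|F\|_{\mathcal C^2}).
\]
The sum of the four pullbacks is $4F+2t\mathcal KF+O(s\|F\|_{\mathcal C^2})$.

These maps are products of words. Indeed $\exp(stV_1)=D_s^{-1}\exp(tV_1)D_s$. The word $\mathsf{spfs}$ has product $z/(1+\sigma x)$, and its conjugate by the homothety of ratio $\pm s/(6\sigma)$ is $\exp(\pm sV_0/6)$. The partial products have $\chi=O(1/s)$ or $\chi=O(s/(\sigma\kappa))$. By \eqref{eq:flat} these words have defect $\sigma/s+s/\kappa=O(s/\kappa)$. The same holds for undoing $\gamma g\gamma^{-1}$, because $\gamma$ preserves the integer spans of the commuting pairs $U_0,U_1$ and $V_0,V_1$.

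Suppose that $w$ has product $\gamma$ and error $F+O(R\varepsilon)$ modulo $\g$. Then $g$, followed by $w$ and by $(\gamma g\gamma^{-1})^{-1}$, again has product $\gamma$. Fix $k\in\{1,3\}$ and make nine such passes. In the five odd passes use $g=\id$ and the four maps with $t=-5/(2k)$. In the four even passes use the four maps with $t=-2/k$. The new word has product $\gamma$, and its error modulo $\g$ is
\[
(5+4\gamma^*)(1-\mathcal K/k)F+O\big((R/s+s/\kappa)\varepsilon\big),
\]
provided that $\|F\|_{\mathcal C^2}=O(\varepsilon)$.

Apply this first with $k=1$, which costs one derivative, and then with $k=3$. By Step 2 the fibered term disappears. In (1) take $s=\kappa^{64}$ and then $\kappa^{32}$. In (2) take $s=\kappa^{16}$ and then $\kappa^8$; the passes of Step 1 are then applied with $|x|\le2$. The defects are $\kappa^{31}$ and $\kappa^7$, and the number of passes is $7\cdot9\cdot9=567$.
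\end{proof}

\section{Proof of Proposition \ref{prop:ren}}

\subsection{The program}

A point $\zeta$ in the plane of a vertex $v$ will be represented by the datum $\delta\zeta$ at an address $b_v$. We first choose $\delta$.

For a gate edge ending at $v'$, factor $g_e(\lambda^+)=\Lambda_{v'}\circ g_e^0$, where $\Lambda_{v'}$ is the diagonal linear part and $g_e^0$ is a translation. For the other non-erasing edges put $g_e^0=g_e(\lambda^+)$ and $\Lambda_{v'}=\id$. Apart from the two edges with $g_e=\mathsf i$, these maps are products of words in the direct letters and $\mathsf s$. The words can be chosen so that their partial products and the inverses of these have Laurent entries of absolutely bounded degree, and hence norms $O(\kappa^{-C_0})$ with $C_0$ absolute. Put $\delta=\kappa^{3C_0+1}\sigma^5$.

To conjugate such a word by the homothety $\delta$, keep its linear letters. Replace $\mathsf t$ by the commutator of $(x,y+1)$ and $(x+\delta y,y)$, which is the translation by $(\delta,0)$. Spell this shear as $\mathsf d_\delta\mathsf u\,\mathsf d_\delta^{-1}$, conjugated by one more homothety $\delta$. As functions of $\zeta$, all partial products then have $\chi=O(\sigma^5)$.

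The \emph{routine} of a non-erasing edge $e\colon v\to v'$ leads from $b_v$ to $b_{v'}$ and has five parts.
\begin{itemize}
\item[(i)] If $v$ has an out-test, expand by $1/\delta$, move the tested coordinate into the place of $y$, apply $\mathsf G_{T,j}$ for the class of $e$, and undo the first two operations.
\item[(ii)] A gap, to be filled below.
\item[(iii)] Apply $\delta g_e^0\delta^{-1}$. If $g_e=\mathsf i$, do so by expanding by $1/\delta$, applying Lemma \ref{lem:protect}(2) and contracting. The two such edges use disjoint halves of the call test.
\item[(iv)] If $v'$ has an in-test, proceed as in (i) with this test.
\item[(v)] Apply $\Lambda_{v'}$.
\end{itemize}
Its product is $\delta g_e(\lambda^+)\delta^{-1}$. The \emph{entrance} starts at address $2$. It applies $\mathsf a$, $\mathsf b$, the homothety $\sigma^3$, the translation by $(2,0)$ and the homothety $\delta$. It ends with part (iv) for the extra class at the hub.

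We let these words share steps as follows. In (i), the letters before the first gate are shared by all edges leaving $v$. The letters after the last gate of (iv) are shared by all words ending at $b_{v'}$. In Lemma \ref{lem:protect}(2), the letters between the last gate before $\mathsf i$ and the first gate after it are shared by all $1134$ passes. Thus different words separate or join only at gates of one test, with different classes.

Put jumps between consecutive letters, so that addresses can be chosen freely. Give the shared $\mathsf i$ the source $0$, and choose the shared endpoints of gates far apart. Each group of seven gates has at most one shared endpoint. So the groups can be placed one after another on arithmetic progressions with large differences, without collisions. Give unused addresses to everything else.

Next we fill the gaps, one at a time. Jump from the beginning of the gap to an address $t$ beyond all those used so far. By Lemma \ref{lem:correct}(1), the projective error of all steps of the routine written so far, minus $\partial_\nu$ of its product, lies in $\Sigma$. It has absolutely bounded degree, because the partial products do. By Lemma \ref{lem:correct}(2) there is a block at $t$ which cancels it. Return to the end of the gap by Lemma \ref{lem:wait}. Restoring the terms subtracted after Lemma \ref{lem:perfect}, we conclude that the routine, with product $g=\delta g_e(\lambda^+)\delta^{-1}$, has projective error exactly
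\begin{equation}\label{eq:exact}
\partial_\nu g+g^*G(b_{v'})-G(b_v).
\end{equation}

Let $\varsigma(e)$ and $\omega$ be the paths that execute the routines and the entrance. They are now fixed for all non-erasing $e$. Choose a multiple $\vartheta$ of $4$ exceeding their lengths.

Put $\mathsf r=\mathsf{sfs}$ and $m_\pm(z)=z/(1\pm\sigma x/4)$, a conjugate of $\mathsf{spfs}$. The routine of $e_{\mathsf a}$ expands by $1/\delta$, applies $\vartheta/4$ times the word
\begin{equation}\label{eq:erase}
m_+\,\mathsf a\,\mathsf r\,\mathsf a\,\mathsf r\,m_-\ \ m_-\,\mathsf r\,\mathsf a\,\mathsf r\,\mathsf a\,m_+,
\end{equation}
contracts by $\delta$ and applies $\Lambda(\lambda^+)$. It is written on new consecutive addresses and joined to $b_v$ and $b_{v'}$ by jumps. The routine of $e_{\mathsf b}$ is the same with $\mathsf b$. This completes the program, determines $N$ and proves (a).

There is no circularity. The words were chosen without reference to $N$, to the value of $\lambda$, or to the program-dependent parts of the sets $K_e$ and $J_{T,j}$.

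\subsection{Estimates}

Below, $C$ denotes absolute constants. We take $A$ much larger than all of them, and then
\[
n=6A,\qquad r=2n(3A+2).
\]
Let $(f_e)\in\mathcal M(\lambda)$. Evaluated on $(\Xi_e)$, the quantities $\nu_j$ and $G(b_v)$ are $O(\kappa^{2A-C})$. Put $\tilde\lambda_j=\lambda_je^{\nu_j}$ and
\[
\lambda'=\tilde\lambda^+,\qquad\Phi_v(\zeta)=(b_v,0)+\sigma\,\exp(G(b_v))\big(\delta(\tilde\lambda)\zeta\big).
\]
By \eqref{eq:adm}, $\kappa'=\lambda'_1$ satisfies
\begin{equation}\label{eq:kappa}
\kappa'=O(\kappa^{1+1/(2n)}),\qquad\kappa^{3A+1}=O(\kappa'^{\,3A}).
\end{equation}

\emph{Non-erasing edges.} Let $h_i$ send $\zeta$ to the point at which the unperturbed execution of the routine of $e$, on the datum $\delta\zeta$, enters its $i$-th edge $e_i$. Let $\zeta$ be within $3\kappa'$ of $K_e$. In parts (i) and (iv), the tested coordinate is within $O(\kappa')=o(\kappa)$ of the required class, by the definition of the tests. So $h_i(\zeta)$ is always within $o(\kappa)$ of $K_{e_i}$.

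By construction and by \eqref{eq:tame}, each $h_i$ is projective, with bounded coefficients and with denominator bounded away from zero, and $\|(Dh_i)^{-1}\|\le\kappa^{-C}$. In particular all derivatives of $h_i$ are $O(1)$.

Write $X_e=\Xi_e+Z_e$ and $f_e'=g_e(\lambda')\circ(\id+X')$. Then $\id+X'$ is the composition of the maps $\psi_i=h_i^{-1}\circ(\id+X_{e_i})\circ h_i$ and of two projective maps, within $O(\kappa^{2A-C})$ of the identity, which account for $G$ and $\nu$. If $H_i$ is the matrix of $h_i$ and $\rho_i$ is its denominator, then in homogeneous coordinates
\[
\psi_i(\zeta)=\big[(1,\zeta)+\rho_i(\zeta)\,H_i^{-1}\big(0,X_{e_i}(h_i(\zeta))\big)\big].
\]
Hence \eqref{eq:class} gives
\[
\psi_i=\id+h_i^*X_{e_i}+O(\kappa^{4A-C}),\qquad D^j(\psi_i-\id)=O(\kappa^{2A-C-j})\quad(0\le j\le r),
\]
where $C$ does not depend on $j$. In the coordinate $\zeta/\kappa$ these maps are $\mathcal C^r$-close to the identity, and their number does not depend on $\kappa$. So their composition is defined on $P_e(\lambda')$, the derivative bounds in (b) hold, and
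\begin{equation}\label{eq:high}
|D^rX'|\le\kappa^{-r}.
\end{equation}

Up to $O(\kappa^{4A-C})$, the field $X'$ is the sum of the first order terms. By \eqref{eq:exact}, those coming from $(\Xi_e)$ cancel against those coming from $G$ and $\nu$. There remains $\sum h_i^*Z_{e_i}$, to which Section \ref{s:rest} applies with $\varepsilon=\kappa^{3A-4}$:
\begin{itemize}
\item the words of Lemma \ref{lem:protect} have defect at most $\kappa^7$;
\item the homotheties between the scales $\delta$ and $1$ have defect $\sigma/\kappa$;
\item the affine words in (iii) and (v) have defect $\sigma^6$;
\item part (ii) has $\chi=O(\delta/\sigma)$ by \eqref{eq:tame}, and so defect at most $\sigma$ by \eqref{eq:flat}.
\end{itemize}
For the first two items we use that $g_e^0$ and its inverse have bounded derivatives whenever part (iv) is present. Therefore $X'=\Xi'+Z'$ on $P_e(\lambda')$, with $\Xi'\in\g$ and
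\begin{equation}\label{eq:low}
|\Xi'|=O(\kappa^{3A-C}),\qquad|Z'|=O(\kappa^{3A+3}).
\end{equation}
The set $P_e(\lambda')$ is a union of squares of side $2\kappa'$, and $D^r\Xi'=0$. The interpolation inequality on these squares, with \eqref{eq:kappa}--\eqref{eq:low}, gives for $0\le j\le r$
\[
|D^jZ'|=O\Big(\kappa'^{\,-j}\big(\kappa^{3A+3}+(\kappa'/\kappa)^r\big)\Big)=O\big(\kappa'^{\,-j}\kappa^{3A+2}\big)=o\big(\kappa'^{\,3A-j}\big).
\]
Also $|\Xi'|\le\kappa'^{\,2A}$. So \eqref{eq:class} holds for $f'_e$.

\emph{Erasing edges.} An eraser at address $c$ enters its erasing edge at $(\sigma^2(c+\sigma x),\sigma^5y)$. By \eqref{eq:class2} and Taylor's formula, it acts on bounded data as
\begin{equation}\label{eq:eraser}
z\longmapsto\big(x+\alpha_0+\alpha_1(c/\sigma+x),\ 0\big)+O(\sigma^9)\quad\text{in }\mathcal C^2.
\end{equation}
Here $|\alpha_0|\le\sigma^5$ and $|\alpha_1|\le\sigma^8$, and neither depends on $c$.

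In each half of \eqref{eq:erase} the two erasers are four addresses apart, and one of them is conjugated by $x\mapsto-x$. The first order errors in $x$ of the two pairs are thus $2\alpha_1x\mp4\alpha_1/\sigma$. Pulled back by $m_\pm$, which commute with $\pi$, they add up to
\[
4\alpha_1x-\frac{4\alpha_1}\sigma\Big((1+\sigma x/4)^2-(1-\sigma x/4)^2\Big)=0.
\]
The second order terms are $O(\sigma^{10})$. The non-erasing edges, $G$ and $\nu$ contribute $O(\kappa^{2A-C})$. Hence $\|\Lambda(\lambda')^{-1}f'_e-\pi\|_{\mathcal C^2}=O(\sigma^9)=o(\sigma'^{\,8})$. This proves (b).

Finally, (c) follows from \eqref{eq:eraser}, since all other errors in the entrance are $O(\kappa^{2A-C})$ in $\mathcal C^1$. \qed

\section{Proof of Theorem \ref{thm:main}}

Until Section \ref{s:high}, $M$ is a surface.

\subsection{The open set}

Take $\mu=1/(15N)$ and $\lambda_j=\kappa^{2^{(j-1)/n}}$ for $j\ge1$. All the ratios in \eqref{eq:adm} equal $2^{1/n}$, which lies strictly between the bounds. A renormalization permutes these ratios cyclically, and changes them and $\mu$ by $O(\kappa)$. Since the successive values of $\kappa$ decrease superexponentially, we can fix the initial $\kappa$ so small that Proposition \ref{prop:ren} applies indefinitely to every element of $\mathcal M(\lambda)$.

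Put $f_e^0=g_e$ for non-erasing edges and $f_e^0=\Lambda\circ(X,-\beta_eY)$ for erasing ones, where $0<\beta_e<\sigma^8/10$. Fix $\beta_{e_{\mathsf b}}$. Put $\beta_{e_{\mathsf a}}=e^{-L}$, with $L$ large and chosen last.

Whenever $f_e^0$ preserves orientation, subdivide $e$ by a new vertex and write $f_e^0$ as a reflection followed by an orientation reversing map. Place the relevant bounded parts of the planes of all vertices affinely, disjointly and with the same orientation in a coordinate disc of $M$. By Lemma \ref{lem:disj}, we now have finitely many orientation reversing embeddings of disjoint closed discs, the \emph{pieces}, with disjoint images. This remains true after enlarging the pieces slightly.

Every closed surface has a diffeomorphism which maps the coordinate disc onto itself and reverses its orientation. By the disc theorem \cite{Palais1960}, it can be modified inside this disc to a $\mathcal C^\infty$ diffeomorphism $f_0$ which extends all these embeddings.

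For $f$ in a small $\mathcal C^r$-neighborhood $\mathcal O$ of $f_0$, the restrictions of $f$ or $f^2$ to the sets $P_e$ form an element of $\mathcal M(\lambda)$, with all $\Xi_e=0$. We take $\mathcal O$ so small that $\|Df\|$ and $|\det Df|$ are within a factor $2$ of those of $f_0$.

Let $W=\{(2,0)+\sigma z:|z|\le1\}$, in the plane of the hub. By the disc theorem, a conjugation turns $W$ into any prescribed ball, so it suffices to treat this one.

\subsection{Birkhoff irregularity}

Fix $f\in\mathcal O$. Let $\kappa_k$ and $\sigma_k$ be the parameters of its $k$-th renormalization, and extend $\varsigma$ to paths by concatenation. In Proposition \ref{prop:ren}(c) we have $|z'|\le1$. So by (b), (c) and induction, every $x\in W$ follows the infinite path
\begin{equation}\label{eq:itin}
\omega\ \varsigma(\omega)\ \varsigma^2(\omega)\cdots,
\end{equation}
spending one or two iterates on each edge. By (a), the length of $\varsigma^k(\omega)$ lies between $\vartheta^k$ and $O(\vartheta^k)$.

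Let $S(t)$ be the number of visits to $P_{e_{\mathsf a}}$ before time $t$. Let $t_k$ and $t_k'$ be the times at which the subpaths $\varsigma^k(e_{\mathsf a})$ and $\varsigma^k(e_{\mathsf b})$ of $\varsigma^k(\omega)$ end. By (a),
\[
S(t_k)=S(t_k')\ge\vartheta^k,\qquad t_k'-t_k\ge\vartheta^k,\qquad t_k'=O(\vartheta^k).
\]
Hence there is $c_0>0$, depending only on the program, such that for large $t$ and $k$
\begin{equation}\label{eq:osc}
S(t)\ge c_0t,\qquad\frac{S(t_k)}{t_k}\ge(1+c_0)\frac{S(t_k')}{t_k'}.
\end{equation}
So $S(t)/t$ diverges. It is the time average of any continuous function which equals $1$ on $P_{e_{\mathsf a}}$ and $0$ on the other pieces. This proves (2).

If two iterates of $W$ met, then \eqref{eq:itin} would be eventually periodic, contrary to \eqref{eq:osc}. While $W$ follows $\varsigma^k(\omega)$, the derivative bounds in (b) and (c) show that its image has diameter at most $C_1^{k+1}\sigma_k$ for some constant $C_1$. This tends to zero, which proves (3).

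\subsection{Lyapunov irregularity}

In this subsection constants may depend on the initial $\kappa$ and on $\beta_{e_{\mathsf b}}$, but not on $L$. Fix $x\in W$, and let $s_1(t)\ge s_2(t)$ be the singular values of $Df^t(x)$ in the coordinate disc. On the pieces we have $\|Df\|=O(1)$. We claim that
\begin{equation}\label{eq:sing}
\log s_1(t)=O(t),\qquad\log s_2(t)=-L\,S(t)+O(t).
\end{equation}

The upper bound for $s_1$ is clear. Let $T_k$ be the time at which $\varsigma^k(\omega)$ begins. On $W$, the map $f^{T_k}$ is composed of the first $k$ maps $z\mapsto z'$ of Proposition \ref{prop:ren}(c), the map $z\mapsto(2,0)+\sigma_kz$, and $k$ charts $\Phi_{\rm hub}$. The maps $z\mapsto z'$ preserve a horizontal cone, in which the $j$-th one shrinks lengths by a factor no smaller than $\sigma_j^3$. The $j$-th chart shrinks lengths by a factor no smaller than $\kappa_j^A$. Since $\log(1/\kappa_j)=O(2^j)$ and $T_k\ge\vartheta^{k-1}$, we get $\log s_1(T_k)\ge-O(T_k)$.

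For $T_{k-1}\le t\le T_k$ we have $s_1(T_k)\le e^{O(T_k)}s_1(t)$ and $T_k=O(t)$. This gives the first part of \eqref{eq:sing}. The second follows because $\log|\det Df^t(x)|=-L\,S(t)+O(t)$.

Let $v_t$ be a unit vector with $\|Df^t(x)v_t\|=s_2(t)$. Then
\[
s_1(t+1)\,|\sin\angle(v_t,v_{t+1})|\le\|Df^{t+1}(x)v_t\|=O(s_2(t)).
\]
By \eqref{eq:osc} and \eqref{eq:sing}, the angle between the lines of $v_t$ and $v_{t+1}$ is at most $e^{-(L-C_2)S(t)-t}$ for large $t$, where $C_2$ does not depend on $L$. Let $L>C_2$. Since $S$ is non-decreasing, these lines converge to the line of a unit vector $v$, which makes an angle $O(e^{-(L-C_2)S(t)})$ with that of $v_t$. Thus
\[
s_2(t)\le\|Df^t(x)v\|\le s_2(t)+O\big(s_1(t)\,e^{-(L-C_2)S(t)}\big),
\]
and consequently
\[
\frac1t\log\|Df^t(x)v\|=-\big(L+O(1)\big)\frac{S(t)}t .
\]
If $L$ is large enough, \eqref{eq:osc} shows that the left side has no limit. This proves (1), and completes the proof for surfaces.

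\subsection{Higher dimensions}\label{s:high}

Let $\dim M=d\ge3$. Take the above $f_0$ on $S^2$. Let $\mathbb D$ be the closed unit ball of $\mathbb R^{d-2}$, let $R$ be a reflection of $\mathbb D$, and put $F_0=f_0\times bR$ with $b>0$ small. Then $S^2\times\{0\}$ is normally attracting, and its normal contraction dominates any prescribed power of the tangential rates.

We use the persistence of normally hyperbolic manifolds and the smoothness of their stable fibrations under such rate conditions \cite{HPS1977,Fenichel1977}. They give, for every $F$ that is $\mathcal C^{r+1}$-close to $F_0$, a map $f\in\mathcal O$ and a $\mathcal C^1$ submersion $\Pi\colon S^2\times\mathbb D\to S^2$, close to the projection, with $\Pi\circ F=f\circ\Pi$. The fibers of $\Pi$ are the strong stable manifolds.

By domination, $\|DF^tv\|$ and $\|Df^tD\Pi v\|$ have bounded ratio whenever $D\Pi v\ne0$. So (1)--(3) hold for $F$ on $\Pi^{-1}(W)$, which contains a ball independent of $F$. The orbits of this ball stay in the products of the slightly enlarged pieces with $\mathbb D$. On these products $F_0$ consists of orientation preserving embeddings of disjoint balls with disjoint images, all inside one $d$-ball. By the disc theorem they extend to a diffeomorphism of $M$. Each small perturbation of this diffeomorphism agrees near those orbits with some $F$ as above, obtained by a cutoff. Theorem \ref{thm:main} follows with $r_0=r+1$. \qed

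\end{document}
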